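# POINTWISE OPTIMALITY OF THE MAXIMUM LIKELIHOOD ESTIMATOR FOR DATA CORRUPTED WITH ADDITIVE NOISE

Claude

*Autonomous unpublished manuscript*

We consider the nonparametric maximum likelihood (ML) estimator of a distribution function observed through additive noise. The distribution function may be unrestricted, concave, or have an $s$-monotone density. We prove that, up to logarithmic factors, the errors of the estimator and its derivatives attain the two-point lower bound at every distribution function and at all points simultaneously. The result is nonasymptotic and assumes no smoothness of the distribution function. It covers noise that is a sum of exponential variables of either sign, such as Laplace noise, and the case of no noise. For bounded variables it covers ordinary smooth noise of any integer order with regular tails. The main step is a multiscale version of Marshall's lemma for the ML estimator.

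**1. Introduction.** Suppose that we observe $Z_i=X_i+\varepsilon_i$, $i=1,\dots,n$. All $X_i$ and $\varepsilon_i$ are independent, the $X_i$ have an unknown distribution function $F$, and the $\varepsilon_i$ have a known density $k$. The observations then have density

$$g_F(z)=\int k(z-x)\,dF(x). \tag{1}$$

The aim is to recover $F$, and possibly its derivatives, at given points.

Kernel estimators do this at optimal rates if their bandwidth is well chosen [Fan (1991), Dattner, Goldenshluger and Juditsky (2011)]. The ML estimator has no tuning parameter and respects shape constraints. The question is whether it pays for this in accuracy.

Its local behavior has proved hard to analyze. Groeneboom and Wellner (1992) conjectured cube root asymptotics for decreasing $k$, and Jongbloed (1998) treated exponential noise, where the estimator is explicit. For concave $F$ and decreasing $k$, Jongbloed and van der Meulen (2009) obtained $n^{2/5}$ asymptotics for a least squares estimator and conjectured the same for the ML estimator. The application behind their paper had smooth noise, which their model excludes. Without noise, convex densities were treated by Groeneboom, Jongbloed and Wellner (2001), whereas the theory of Balabdaoui and Wellner (2007) for higher orders of monotonicity rests on a conjecture about the spacing of knots. For Laplace noise, Scricciolo (2018) and Xiong, Ju and Rao (2026) derive Wasserstein rates from global Hellinger rates.

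These pointwise results and conjectures concern points where $F$ is smooth. We ask whether the estimator is as accurate as possible for each individual $F$. The benchmark is the local modulus of continuity $\omega_{j,x}(F;\delta)$, the largest change in $F^{(j)}(x)$ that is possible within the model while $g_F$ moves by at most $\delta$ in Hellinger distance. No estimator can beat its value at $\delta\asymp n^{-1/2}$ both at $F$ and at a nearby alternative [Donoho and Liu (1991), Cai, Low and Xia (2013)]. Cator (2011) proved optimality of this kind for the monotone least squares estimator.

Our main result, Theorem 6.1, is that with probability at least $1-1/n$,

$$|\hat F_n^{(j)}(x)-F^{(j)}(x)|\le 32\,\omega_{j,x}\Big(F;\frac{C\log^4n}{\sqrt n}\Big)$$

for all $x$ and all derivatives provided by the shape constraint. (For extremely heavy tails, $\log n$ is replaced by the logarithm of a high quantile.) Atoms, gaps, flat parts, singular parts and endpoints of the support are all allowed. At smooth points this gives, up to logarithms, the rates conjectured in the problems above, for the kernels described in Section 2.

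The closest earlier work is that of Han, Martínez León and Qian (2026). By comparing the ML estimator with local perturbations, they obtain nearly parametric Hellinger bounds on fixed intervals for arbitrary Gaussian and Poisson mixtures. In our models the mixture density cannot in general be estimated that well. We have to localize at a much smaller scale, which depends on the data.

To do so, we solve the two-point problem *at the fitted distribution*. Its solution yields a test function that can be inserted in the likelihood equations. We show that such a function, whatever distribution it belongs to, is controlled by the probabilities of intervals, at a logarithmic cost. No information on the knots of the estimator is needed.

Several ingredients are borrowed. The duality between two-point problems and test functions goes back to Donoho and Liu (1991) and Juditsky and Nemirovski (2009), and the use of midpoints of densities to van de Geer (1993). Our decay estimates use the hole-filling device of Widman (1971) and resemble those for spline projections [de Boor (1976)].

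We do not obtain limit distributions, and the powers of the logarithm are probably not optimal. Noise that is supersmooth, compactly supported or of noninteger order is not covered.

Section 2 defines the models and the estimator, and Section 3 recalls the lower bound. The test functions are constructed in Section 4. Section 5 contains the Marshall lemma, and Section 6 the main theorem and its consequences. The key estimate is proved in the Appendix.

**2. The maximum likelihood estimator: definition and properties.**

2.1. *The models.* Fix an integer $s\ge0$. For $s=0$, let $F_\theta$ be the distribution function of the unit mass at $\theta$. For $s\ge1$, let $F_0$ be that of the unit mass at zero, and put

$$F_\theta(x)=1-(1-x/\theta)_+^s,\qquad x\ge0,\ \theta>0 .$$

The model $\mathcal F$ consists of the mixtures $\int F_\theta\,d\mu(\theta)$, where $\mu$ is a probability measure on a set $\Theta$ specified below. Thus $s=0$ means no shape constraint and $s=1$ means concavity. For $s\ge2$, apart from a possible atom at zero, the density is $s$-monotone.

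We write $k_\theta=g_{F_\theta}$ and, for a finite signed measure $\sigma$,

$$K\sigma=\int k_\theta\,d\sigma(\theta),\qquad G_\sigma(I)=\int_IK\sigma .$$

The mass of $\sigma\ge0$ is $|\sigma|$. The true mixing measure is $\mu$, and $g=K\mu$, $G=G_\mu$.

The integer $m$ will be the order of the noise, and $d=m+s$. Throughout, $n\ge3$ and one of the following two assumptions holds.

ASSUMPTION A. The noise is $\sum_{i=1}^mE_i/b_i$, with independent standard exponential $E_i$ and nonzero real $b_i$. Here $m\ge0$ and $d\ge2$. We take $\Theta=\mathbb R$ if $s=0$, $\Theta=(0,\infty)$ if $m=0$, and $\Theta=[0,\infty)$ otherwise.

ASSUMPTION B. We take $\Theta=[0,1]$, and for some $m\ge1$:

(i) either $k=0$ on $(-\infty,0)$ and $k>0$ on $(0,\infty)$ (the one-sided case), or $k$ is bounded away from zero on bounded sets (the two-sided case);

(ii) $k^{(m)}$ exists and is Lipschitz on $(-\infty,0)$ and on $(0,\infty)$, the functions $k,\dots,k^{(m-2)}$ are continuous at zero, and $k^{(m-1)}$ has a jump $c_0\ne0$ there;

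(iii) $\int y^2k(y)\,dy<\infty$, and $k^{(i)}/k$ is essentially bounded on $\{|y|\ge1,\ k(y)>0\}$ for $i\le m+1$.

If $m=1$ we use the upper semicontinuous version of $k$.

REMARK 2.1. Both assumptions allow Laplace noise and gamma noise with integer shape. Assumption B also allows, for example, finite mixtures of exponential densities and $k(y)=\gamma(1+y)^{-\gamma-1}$, $y\geq0$, with $\gamma>2$. For decreasing $k$ and $m=1$, condition (ii) is the smoothness condition of Jongbloed and van der Meulen (2009).

Under Assumption B put $R=n$. Under Assumption A let $R$ be any number with

$$R\ge n,\qquad R^{-1}\le|b_i|\le R,\qquad \mathbb P(|Z_1|>R\text{ or }0<Z_1<1/R)\le1/n. \tag{2}$$

Such an $R$ always exists, and the estimator does not use it. For fixed noise we can take $\log R=O(\log n)$ if $X_1$ has a moment of some positive order (and, if $m=0$, one of negative order).

The letters $C,C',C_0$ denote constants that depend only on $d$ under Assumption A, and only on $k$ and $s$ under Assumption B.

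2.2. *Maximum likelihood.* Let $\mathbb G_n$ be the empirical measure of the observations. An ML estimator $\hat F_n=\int F_\theta\,d\hat\mu$ is a maximizer of $\int\log g_F\,d\mathbb G_n$ over $\mathcal F$; see Lindsay (1983) for existence. Our results hold for every maximizer. Write $\hat g=K\hat\mu$ and $\hat G=G_{\hat\mu}$. Differentiating the log likelihood in the direction of $\sigma/|\sigma|$ gives

$$\int\frac{K\sigma}{\hat g}\,d\mathbb G_n\le|\sigma|\qquad\text{for all finite }\sigma\ge0. \tag{3}$$

We compare distributions of the observations in the multiscale distance

$$\Delta(P,P')=\sup_I\big|\sqrt{P(I)}-\sqrt{P'(I)}\big|,$$

where $I$ ranges over all intervals, including single points. The next standard lemma is our only probabilistic input for the upper bounds.

LEMMA 2.2. *With $a_n=4\sqrt{\log n/n}$, we have $\mathbb P\{\Delta(\mathbb G_n,G)>a_n\}\le1/n$.*

PROOF. We may take $G$ uniform on $[0,1]$. For fixed $I$, Okamoto's (1958) inequality states that $|\sqrt{\mathbb G_n(I)}-\sqrt{G(I)}|\ge c$ has probability at most $2e^{-nc^2}$. Apply it with $c=a_n/2$ to the at most $n^2$ intervals with endpoints $i/n$. Any other interval lies between two of these (the smaller possibly empty) whose lengths differ from its own by at most $2/n$. This costs a further $\sqrt{2/n}\le a_n/2$. □

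**3. Lower bound on local minimax risk.** Let $0\le j\le s$, and let $x$ be real, with $x>0$ if $s\ge1$. Derivatives are right derivatives. With $H^2(g_1,g)=\frac12\int(\sqrt{g_1}-\sqrt g)^2$, define

$$\omega_{j,x}(F;\delta)=\sup\big\{|\tilde F^{(j)}(x)-F^{(j)}(x)|:\tilde F\in\mathcal F,\ H(g_{\tilde F},g_F)\le\delta\big\}.$$

We often abbreviate this to $\omega(\delta)$. It is finite, since $F_\theta^{(j)}(x)$ is bounded in $\theta$. As $H^2$ is convex in its first argument, mixing $\tilde F$ with $F$ shows that

$$|\tilde F^{(j)}(x)-F^{(j)}(x)|\le\omega(\delta)\max\{1,H^2(g_{\tilde F},g_F)/\delta^2\},\qquad\tilde F\in\mathcal F. \tag{4}$$

In particular, $\omega(c\delta)\le c^2\omega(\delta)$ for $c\ge1$. The following is Le Cam's two-point bound.

PROPOSITION 3.1. *For all $F$, $j$ and $x$ there is an $\tilde F\in\mathcal F$ with the following property. Under $F$ or under $\tilde F$, any estimator of the $j$th derivative at $x$ has an error of at least $\omega_{j,x}(F;1/(2\sqrt n))/3$ with probability at least $1/8$.*

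PROOF. Choose $\tilde F$ that attains more than two thirds of the supremum, if the supremum is positive. The laws of the two samples are at total variation distance at most $1/\sqrt2$. So the two error probabilities sum to at least $1-1/\sqrt2>1/4$. □

**4. Least favorable perturbations.** We need a small background measure $\eta$ of mass $1/R$. Under Assumption A it has a density proportional to $(1+|\theta|)^{-2}$ on $\Theta$. Under Assumption B it is concentrated at zero. Outside a fixed null set, $K\eta$ is positive wherever some $k_\theta$ is.

Let $\mu_0,\mu_1$ be arbitrary probability measures on $\Theta$, and put $\nu=\mu_0+\eta$. Let $t$ be a function on $\Theta$ of one of two types.

(T1) $t(\theta)=\lambda\{F_\theta^{(j)}(x)-c_1\}$, with constants $\lambda,c_1$ such that $\sup|t|\le1/2$. In this case put $w_0=0$.

(T2) $t(\theta)=\int w_0k_\theta$, where $w_0=\lambda\mathbf 1_I$ for an interval $I$ and $|\lambda|\le1/2$.

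Let $\mu^*$ maximize

$$\int t\,d\sigma-\int\Big\{K\sigma-K\nu-2K\nu\log\frac{K\sigma+K\nu}{2K\nu}\Big\}\,dy \tag{5}$$

over the measures $0\le\sigma\le2R(\nu+\mu_1)$. A maximizer exists: the densities of these measures form a weakly compact convex subset of $L^2(\nu+\mu_1)$, on which (5) is concave and norm continuous. Define

$$u=K(\mu^*-\nu),\qquad\rho=K(\mu^*+\nu),\qquad w=u/\rho,\qquad\Phi(\theta)=\int wk_\theta-t(\theta),$$

with $0/0=0$. Note that $|w|\le1$. We write $\rho(I)=\int_I\rho$ and $\|\varphi\|^2=\int\varphi^2\rho$.

LEMMA 4.1.

(i) *$\|w\|^2\le\int t\,d(\mu^*-\nu)$, and $|\mu^*|\le10$.*

(ii) *$\int t\,d(\mu_1-\mu^*)\le\int wK(\mu_1-\nu)-\|w\|^2$.*

(iii) *For $0\le r\le2R$, the measure $\mu^*-r\nu$ is nonpositive on $\{\Phi>0\}$ and nonnegative on $\{\Phi<0\}$.*

(iv) *If $\mu_0=\hat\mu$, then $\int w\,d\mathbb G_n\le\int wK\nu+\frac12\|w\|^2+\frac1{2R}$.*

PROOF. The derivative of the expression in braces with respect to $K\sigma$, at $\sigma=\mu^*$, is $w$. Hence $\int\Phi\,d(\sigma-\mu^*)\ge0$ for all feasible $\sigma$. The choices $\sigma=\nu$ and $\sigma=\mu_1$ give the first part of (i) and (ii), because $\int wu=\|w\|^2$. Since $wu\ge K\mu^*-3K\nu$, we get $|\mu^*|-3|\nu|\le(|\mu^*|+|\nu|)/2$, so $|\mu^*|\le7|\nu|\le10$. Further, $\mu^*$ must vanish on $\{\Phi>0\}$ and equal its upper bound on $\{\Phi<0\}$. This gives (iii).

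For (iv), at the observations we have

$$w\le\frac{K\mu^*-\hat g}{K\mu^*+\hat g}\le\frac{K\mu^*-\hat g}{2\hat g}.$$

By (3), $\int w\,d\mathbb G_n\le\frac12(|\mu^*|-1)=\frac12\int u+\frac1{2R}$. Finally, $u=w\rho=2wK\nu+wu$. □

The following estimate is the core of the paper. Its constant does not depend on $\mu_0$, $\mu_1$ or $t$, so these may depend on the data.

PROPOSITION 4.2. *Let $P$ be a probability measure with $\Delta(P,G)\le a$, where $a\ge n^{-1/2}$. Put $a_0=\Delta(G_{\mu_0},G)$ and $\mathcal E=\|w\|+\|w_0\|$. Then*

$$\Big|\int w\,d(P-G)\Big|\le Ca\big\{\mathcal E\log^{3/2}R+(a+a_0)\log^2R\big\}.$$

The proof is in the Appendix.

**5. A multiscale Marshall lemma.** Marshall's lemma says that the least concave majorant of an empirical distribution function is at least as close to a concave truth as the empirical distribution function itself. Dümbgen, Rufibach and Wellner (2007) gave an analogue for the least squares estimator of a convex density. Here is a version for the ML estimator that holds at all scales.

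THEOREM 5.1. *If $\Delta(\mathbb G_n,G)\le a$ and $a\ge n^{-1/2}$, then $\Delta(\hat G,G)\le Ca\log^2R$.*

PROOF. Put $a_0=\Delta(\hat G,G)$ and $\gamma=a_0/20$. Suppose that $a_0>C'a\log^2R$ for a large constant $C'$. Fix an interval $I$, and apply Section 4 with $\mu_0=\hat\mu$, $\mu_1=\mu$ and $t$ of type (T2), where

$$\lambda=\pm\frac{\gamma}{\sqrt{G_\nu(I)}+2\gamma}.$$

By Lemma 4.1(i) and the Cauchy–Schwarz inequality,

$$\|w\|^2\le\lambda\int_Iu\le\|w_0\|\,\|w\|.$$

Hence $\|w\|\le\|w_0\|=|\lambda|\sqrt{\rho(I)}$ and $|\int_Iu|\le\rho(I)/2$. As $\rho=2K\nu+u$, it follows that $\rho(I)\le4G_\nu(I)$. Therefore $\|w_0\|\le2\gamma$, $\mathcal E\le4\gamma$ and $\int t\,d(\mu^*-\nu)\le4\gamma^2$.

Parts (ii) and (iv) of Lemma 4.1, followed by Proposition 4.2, now give

$$\lambda\{G(I)-G_\nu(I)\}\le4\gamma^2+\int w\,d(G-\mathbb G_n)+\frac1{2R}\le4\gamma^2+Ca(a+a_0)\log^2R\le5\gamma^2,$$

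provided $C'$ is large enough. Using both signs, we get

$$|G(I)-G_\nu(I)|\le5\gamma\sqrt{G_\nu(I)}+10\gamma^2 .$$

This implies $|\sqrt{G(I)}-\sqrt{G_\nu(I)}|\le7\gamma$. Also $0\le\sqrt{G_\nu(I)}-\sqrt{\hat G(I)}\le R^{-1/2}\le a$. Taking the supremum over $I$ gives $a_0\le7a_0/20+a$, a contradiction. □

REMARK 5.2. Theorem 5.1 is deterministic, as is Theorem 6.2 below. Both apply to dependent observations whenever a bound on $\Delta(\mathbb G_n,G)$ is available.

**6. Pointwise optimality of the ML estimator.**

6.1. *The main result.*

THEOREM 6.1. *Let Assumption A or B hold, and let $F\in\mathcal F$ be arbitrary. With probability at least $1-1/n$, every ML estimator satisfies*

$$|\hat F_n^{(j)}(x)-F^{(j)}(x)|\le32\,\omega_{j,x}\Big(F;\frac{C\log^4R}{\sqrt n}\Big)$$

*for all $0\le j\le s$ and all $x$ (all $x>0$ if $s\ge1$).*

By (4), the right-hand side exceeds the lower bound of Proposition 3.1 by a factor of at most $C\log^8R$. The theorem follows by combining Lemma 2.2 and Theorem 5.1 with the next result. It says that for these functionals, closeness on intervals is almost as good as closeness in Hellinger distance.

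THEOREM 6.2. *Let $\tilde F=\int F_\theta\,d\mu_1\in\mathcal F$ satisfy $\Delta(G_{\mu_1},G)\le a$, where $a\ge n^{-1/2}$. Then, for all $j$ and $x$,*

$$|\tilde F^{(j)}(x)-F^{(j)}(x)|\le32\,\omega_{j,x}(F;Ca\log^{3/2}R).$$

PROOF. Put $\delta=C'a\log^{3/2}R$, with $C'\geq1$ large, and $\omega=\omega(\delta)$. We may assume $\delta<1$, since $H\le1$, and $\omega>0$, by (4). Apply Section 4 with $\mu_0=\mu$ and

$$t(\theta)=\pm\frac{\delta^2}{8\omega}\{F_\theta^{(j)}(x)-F^{(j)}(x)\}.$$

Then $\int t\,d\mu=0$, and $|t|\le1/8$ by (4).

If $\mu^*\ne0$, let $\bar\mu=\mu^*/|\mu^*|$. Using $(\sqrt y-\sqrt z)^2\le(y-z)^2/(y+z)$, we find

$$2\sqrt{|\mu^*|}\,H^2(K\bar\mu,g)\le\int(\sqrt{K\mu^*}-\sqrt g)^2\le2\|w\|^2+2/R .$$

As $|\mu^*|\le10$ and $1/R\le\delta^2$, inequality (4) yields

$$\int t\,d\mu^*\le\tfrac18\big\{10\delta^2+\sqrt{10}\,(\|w\|^2+\delta^2)\big\}\le2\delta^2+\tfrac12\|w\|^2 .$$

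This is also true if $\mu^*=0$. Lemma 4.1(i) now gives $\|w\|^2\le5\delta^2$. By Lemma 4.1(ii), and Proposition 4.2 with $a_0=0$,

$$\int t\,d\mu_1\le2\delta^2+\frac1R+\int w\,d(G_{\mu_1}-G)\le4\delta^2,$$

provided $C'$ is large enough. The two signs give the assertion. □

The same theorem shows that confidence bands obtained by inverting a multiscale test, in the spirit of Dümbgen (2003), adapt to every $F$.

COROLLARY 6.3. *Let $\mathcal C_n$ consist of the members of $\mathcal F$ whose observation law is within $\Delta$-distance $a_n$ of $\mathbb G_n$. With probability at least $1-1/n$, we have $F\in\mathcal C_n$, and for all $j$ and $x$ the set $\{\tilde F^{(j)}(x):\tilde F\in\mathcal C_n\}$ has diameter at most $64\,\omega_{j,x}(F;C\log^2R/\sqrt n)$.*

PROOF. Use Lemma 2.2, and Theorem 6.2 with $a=2a_n$. □

6.2. *Rates of convergence.* In this subsection constants may depend on the noise and, if $m=0$, on $x$. Let $e(x,h)$ be the error of best uniform approximation of $F$ on $[x-h,x+h]$ by polynomials of degree at most $s$.

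LEMMA 6.4. *Let $m+j\ge1$ and $0<h\le1$, with $h\le x/2$ if $s\ge1$. Then*

$$\omega_{j,x}(F;\delta)\le Ch^{-j}\{e(x,h)+\delta h^{1/2-m}\}.$$

The proof is in the Appendix. Optimizing over $h$ gives the following.

COROLLARY 6.5. *Suppose that $\log R=O(\log n)$, $m+j\ge1$ and $e(x,h)=O(h^\alpha)$ as $h\downarrow0$, for some $\alpha>j$. Then*

$$\hat F_n^{(j)}(x)-F^{(j)}(x)=O_P\Big(\Big(\frac{\log^8n}{n}\Big)^{(\alpha-j)/(2\alpha+2m-1)}\Big).$$

*If $e(x,h)=0$ for some $h>0$, the error is $O_P(n^{-1/2}\log^4n)$.*

REMARK 6.6. At a smooth point $\alpha=s+1$. Up to logarithms, we then obtain:

- $n^{-1/(2m+1)}$ for unrestricted $F$;
- $n^{-2/(2m+3)}$ for concave $F$ and $n^{-1/(2m+3)}$ for its density, which for $m=1$ match the lower bounds of Jongbloed and van der Meulen (2009);
- $n^{-s/(2s+1)}$ for an $s$-monotone density without noise, with no hypothesis on knots.

The bounds can also be integrated. For $s=0$ we have $\int e(x,h)\,dx\le2h$. So for Laplace noise and $\Theta=[0,1]$, the Wasserstein error is $O_P(n^{-1/5}\log^{8/5}n)$ for every $F$. Xiong, Ju and Rao (2026) obtained $n^{-3/16}\log^{1/2}n$.

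## APPENDIX

We use the notation of Section 4 and write $D$ for differentiation. Put $W=P-G$ and $\beta=2a(a+a_0)$. As $\rho\ge K\mu_0$, every interval $I'$ satisfies

$$|W(I')|\le2a\sqrt{G(I')}+a^2\le2a\sqrt{\rho(I')}+\beta. \tag{6}$$

On the interior of $\Theta$ define $\Psi(\theta)=\theta^s\Phi(\theta)/s!$. For $|c|\le1/2$ put $h_c=(1-c)\mu^*-(1+c)\nu$. By Lemma 4.1(iii),

$$Kh_c=\rho(w-c),\qquad\int\chi\Phi\,dh_c\le0\quad\text{for bounded }\chi\ge0. \tag{7}$$

For $s\ge1$ and bounded $\varphi$ we have

$$\frac{\theta^s}{s!}\int\varphi k_\theta=\int_0^\theta\frac{(\theta-z)^{s-1}}{(s-1)!}\,\mathbb E\varphi(z+\varepsilon_1)\,dz. \tag{8}$$

We shall divide an open interval $J\subset\Theta$, on which $\Psi$ is continuous, into disjoint *cells* of equal length. A cell is *marked* if it contains a zero of $\Psi$. From left to right we group the cells into *blocks* with exactly $d$ marked cells each; one incomplete block may remain.

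For two complete blocks, a *cutoff* is a smooth function $\chi:\mathbb R\to[0,1]$ that equals one between them and is supported in the interior of their convex hull. We require $|\chi^{(i)}|\le C|B|^{-i}$, $i\le d$, on each of the two blocks $B$.

Finally, let $\ell(\tau)$ be the measure of $\{|\varphi|>\tau\}$ for some underlying measure. If $\tau_1\ge\sup|\varphi|$ and $0<\tau_0\le\tau_1$, the Cauchy–Schwarz inequality gives

$$\int_0^\infty\sqrt{\ell(\tau)}\,d\tau\le\tau_0\sqrt{\ell(0)}+\|\varphi\|_{L^2}\log^{1/2}(\tau_1/\tau_0). \tag{9}$$

**Two lemmas on zeros.**

LEMMA A.1. *Suppose that $\prod_{i=1}^p(D+b_i)\varphi$ is a measure of one sign on an open interval. Then this interval splits into at most $2^{p-1}$ intervals on each of which (a version of) $e^{b_1y}\varphi(y)$ is monotone.*

PROOF. This is clear for $p=1$. In general, apply the induction hypothesis to $(D+b_1)\varphi$, and split each interval where that function changes sign. □

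LEMMA A.2. *Let $\rho>0$ be such that $\rho(y)e^{2b_iy}$ is monotone on an interval $U$ for $i=1,\dots,p$. Let $\varphi\in C^p(U)$ have at least $p$ zeros in $U$ on each side of a subinterval $B$. Then*

$$\sup_B\rho\varphi^2\le|U|^{2p-1}\int_U\rho\Big\{\prod_{i=1}^p(D-b_i)\varphi\Big\}^2 .$$

PROOF. Select $p$ zeros on each side, and let $z^-\le z^+$ be the innermost ones. Put $\psi=(D-b_1)\varphi$. For $z^-\le y\le z^+$,

$$\varphi(y)=\int_{z^\pm}^ye^{b_1(y-z)}\psi(z)\,dz .$$

Use $z^+$ if $\rho e^{2b_1y}$ is nondecreasing, and $z^-$ otherwise. In both cases $\sqrt{\rho(y)}\,|\varphi(y)|\le\int_{z^-}^{z^+}\sqrt\rho\,|\psi|$. For $p=1$, apply the Cauchy–Schwarz inequality. For $p>1$, Rolle's theorem gives $p-1$ zeros of $\psi$ on each side of $[z^-,z^+]$, and we use induction. □

**Proof of Proposition 4.2 under Assumption A.** We show that $w$ is close to a function whose level sets consist of $O(\log^2R)$ intervals.

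*Step 1: preparations.* Put $b_i=0$ for $m<i\le d$, and

$$A=D^s\prod_{i=1}^m(1-D/b_i)=\kappa_0\prod_{i=1}^d(D-b_i),$$

where $\kappa_0\neq0$ is a constant. The operator $1-D/b_i$ is the inverse of $\varphi\mapsto\mathbb E\varphi(\cdot+E_i/b_i)$. Together with (8), this shows that $A$ maps $\theta\mapsto(\theta^s/s!)\int\varphi k_\theta$ to $\varphi$. It also shows that

$$\int(A\varphi)K\sigma=\int s!\,\theta^{-s}\varphi\,d\sigma \tag{10}$$

for $\varphi\in C^d$ with compact support in the interior of $\Theta$.

For $i\le m$, the function $\rho$ is the convolution of a positive measure with the density of $E_i/b_i$. Hence $\rho e^{b_iy}$ is nondecreasing if $b_i>0$ and nonincreasing if $b_i<0$. The same is then true of $\rho e^{2b_iy}$. If $s\ge1$, then $\rho$ is also unimodal, because convolution with a log-concave density preserves unimodality [Ibragimov (1956)].

Cut $(-R,0)\cup(1/R,R)$ at $x$, or at the endpoints of $I$, and if $s\ge1$ at a mode of $\rho$. This leaves at most five open intervals $J$. By (2), their complement has $G$-measure at most $a^2$, and hence $P$-measure at most $Ca^2$.

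Until Step 3, let $J\subset\Theta$. On $J$ all functions $\rho e^{2b_iy}$, $i\le d$, are monotone, and

$$A\Psi=v:=w-c,\qquad\text{with a constant }|c|\le1/2. \tag{11}$$

For type (T2), $c$ is the value of $w_0$ on $J$. For type (T1), $\theta^st(\theta)$ is a polynomial of degree at most $s$ on each side of $x$. Its coefficient of $\theta^s$ is $c$, and this is the limit of $t$ at the corresponding end of $\Theta$.

The noise lies in $[-1/(2R),1/(2R)]$ with probability at least $R^{-C}$. Hence $\rho\ge K\eta\ge R^{-C}$ on $J$. Moreover, each $k_\theta$ is Lipschitz on $J$ with constant $R^C$:

- if $m\ge2$, because $|k'|\le2R^2$;
- if $m=1$, because $k_\theta'=b_1(F_\theta'-k_\theta)$, $F'_\theta(y)\le1/y$ and $k_\theta\le R$;
- if $m=0$, because $k_\theta$ is a convex density, so that $|k_\theta'(y)|\le4/y^2$.

Thus $\Psi\in C^d(J)$, and there is an $r_0=R^{-C_0}$ such that $w$ has Lipschitz constant at most $1/(Rr_0)$ on $J$. Divide $J$ into cells of length between $r_0/2$ and $r_0$, or use one cell if $J$ is shorter.

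*Step 2: decay.* Call a block $B$ *good* if its two neighbors are complete and have length at most $2|B|$. There is a $q\le C\log R$ such that any $q$ consecutive complete blocks contain a good block together with its neighbors. Indeed, start in the middle and keep moving to a neighbor that is more than twice as long. This must stop within $\log_2(2R/r_0)$ moves.

Let $\chi$ be a cutoff for two good blocks $B,B'$. Let $U,U'$ be their unions with their neighbors. Leibniz's rule gives

$$A(\chi\Psi)=\chi v+\sum_{\varnothing\ne S\subset\{1,\dots,d\}}\chi^{(|S|)}\Psi_S,\qquad\Psi_S=\kappa_0\prod_{i\notin S}(D-b_i)\Psi .$$

By Rolle's theorem, $\Psi_S$ has at least $|S|$ zeros in each complete block. Also $\prod_{i\in S}(D-b_i)\Psi_S=v$ and $|U|\le5|B|$. So Lemma A.2 gives

$$\int_B\rho\,(\chi^{(|S|)}\Psi_S)^2\le C\int_U\rho v^2,$$

and likewise for $B'$. By (7) and (10), $\int A(\chi\Psi)\rho v=\int\chi\Phi\,dh_c\le0$. Therefore

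$$\int\chi\rho v^2\le C\int_{U\cup U'}\rho v^2. \tag{12}$$

Let $M_i$ be the union of the complete blocks other than the first $iq$ and the last $iq$, and put $e_i=\int_{M_i}\rho v^2$. By (12), $e_i\le C(e_{i-1}-e_i)$ as long as $M_i$ is nonempty. Since $e_0\le C$, it follows that $e_i\le C\vartheta^i$, with $\vartheta<1$ depending only on $d$.

If $|v|>1/R$ somewhere in $M_i$, then $|v|\ge1/(2R)$ on a subinterval of $M_i$ of length $r_0/4$, so that $e_i\ge R^{-C}$. Hence for some $i\le C\log R$ we have $|w-c|\le1/R$ on $M=M_i$, which may be empty. Outside $M$ there are at most $C\log^2R$ marked cells.

*Step 3: level sets.* On each $J\subset\Theta$, define $\tilde w$ to be $c$ on $M$, a value of $w$ on each marked cell outside $M$, and $\min(w,1-1/R)$ elsewhere. On the other intervals $J$, put $\tilde w=\min(w,1-1/R)$. Outside all $J$, put $\tilde w=0$. Then $|\tilde w|\le1$, and $|\tilde w-w|\le1/R$ on every $J$.

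For $0<|\tau|<1$ with $\tau\le1-1/R$, the function $w-\tau$ has the sign of $K(\mu^*-r\nu)$ wherever $\rho>0$. Here $r=(1+\tau)/(1-\tau)\le2R$. On a stretch of unmarked cells, $\mu^*-r\nu$ has one sign by Lemma 4.1(iii). By (10), the same holds for $\prod_{i\le d}(D+b_i)K(\mu^*-r\nu)$. If $J\not\subset\Theta$, then $s\ge1$ and $J\subset(-\infty,0)$, and the latter expression vanishes on $J$.

By Lemma A.1, for $\tau>0$ each of the sets $\{\tilde w>\tau\}$ and $\{\tilde w<-\tau\}$ is therefore a union of at most $N=C\log^2R$ intervals. Let $\ell(\tau)$ be the $\rho$-measure of $\{|\tilde w|>\tau\}$. By (6), and (9) with $\tau_0=1/R$ and $\tau_1=1$,

$$\Big|\int\tilde w\,dW\Big|\le\int_0^1\{2a\sqrt{2N\ell(\tau)}+2N\beta\}\,d\tau\le Ca\sqrt{N\log R}\,\Big(\|w\|+\frac1R\Big)+2N\beta .$$

Since $|\int(w-\tilde w)\,dW|\le Ca^2$, the proposition follows. □

**The regular part of a general kernel.** Let Assumption B hold. Put $k^0(y)=c_0y_+^{m-1}/(m-1)!$. If $m=1$, this is a step function, whose value at zero we choose so that $k-k^0$ is continuous. Then $k^0$ is monotone.

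Let $V\sigma$ be defined as $K\sigma$, with $k^0$ in place of $k$, and put $Q\sigma=K\sigma-V\sigma$. Let $\kappa$ be the $m$th derivative of $k-k^0$, and write $F_\sigma=\int F_\theta\,d\sigma$. For compactly supported $\varphi$ with bounded $m$th derivative,

$$\int\varphi^{(m)}V\sigma=(-1)^mc_0\int\varphi\,dF_\sigma. \tag{13}$$

Fix a smooth function $\zeta$ with support in $(-1,2)$ that equals one near $[0,1]$. Let $Y=(-3,3)$ in the two-sided case and $Y=(0,3)$ in the one-sided case. Write $\|\varphi\|_{BV(J)}$ for the sum of the supremum of $|\varphi|$ and the variation of $\varphi$ on $J$.

LEMMA A.3. *Let $\sigma$ be a finite signed measure on $\Theta$.*

(i) *$\|Q\sigma\|_{BV(Y)}\le C\|K\sigma\|_1$. In the one-sided case, $\|Q\sigma\|_{BV(0,y)}\le C\int_0^y|K\sigma|$ for $y\le3$.*

(ii) *$|K\sigma(y)|+|(K\sigma)'(y)|\le Ck(y)\|K\sigma\|_1$ for almost all $|y|\ge3$.*

(iii) *If $\sigma\ge0$, then $|(Q\sigma)'|\le CK\sigma$ almost everywhere on $Y$.*

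PROOF. In the one-sided case $Q\sigma=c_0^{-1}\kappa*V\sigma$, where $\kappa$ vanishes on $(-\infty,0)$ and has locally bounded variation. Gronwall's inequality gives $\int_0^y|V\sigma|\le C\int_0^y|K\sigma|$ for $y\le3$, and (i) follows.

In the two-sided case, apply (13) to $\varphi(z)=\zeta(z)(k-k^0)(y-z)$. This gives $\|Q\sigma\|_{BV(Y)}\le C\|V\sigma\|_{L^1(Y)}$. It remains to prove

$$\|V\sigma\|_{L^1(Y)}\le C\|K\sigma\|_1. \tag{14}$$

If this fails, there are $\sigma_i$ with $\|V\sigma_i\|_{L^1(Y)}=1$ and $\|K\sigma_i\|_1\to0$. Along a subsequence, $Q\sigma_i$ converges in $L^1(Y)$ by Helly's theorem. Hence $V\sigma_i$ converges to some $v\ne0$ that vanishes on $(-3,0)$. By (13), $dF_{\sigma_i}$ converges to the distribution $D^mv/c_0$, which is supported in $[0,1]$. The Fourier transform of this distribution is entire. It vanishes near zero, because that of $k$ does not and $\|K\sigma_i\|_1\to0$. So $v$ is a polynomial, and therefore zero, a contradiction.

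Thus (14) holds in both cases. For (ii), apply (13) to $\zeta(z)k(y-z)$ and $\zeta(z)k'(y-z)$, and use (14) and Assumption B(iii). The latter also gives $k(y-z)\asymp k(y)$ for $|y|\geq3$ and $-1\le z\le2$. Part (iii) follows from $|(k-k^0)'|\le Ck$ on $[-4,3]$. □

**Proof of Proposition 4.2 under Assumption B.** We may assume $a\le1/4$, since otherwise the bound is trivial. Note that $\|u\|_1\le C\mathcal E$.

*Step 1: reduction to intervals of comparable density.* For $|y|\ge3$ we have $\rho\asymp k$ and $|\rho'|\le C\rho$. Hence $|w|+|w'|\le C\mathcal E$ there, by Lemma A.3(ii). Also $\mathbb P(|Z_1|>y)\le Cy^{-2}$. Integration by parts and the first inequality in (6) bound the contribution of $3\le|y|\le1/a$ to $\int w\,dW$ by $Ca\mathcal E\log n$. The set $|y|>1/a$ contributes at most $Ca^2$, and so does $(-\infty,1/n]$ in the one-sided case.

In the two-sided case $\rho\asymp1$ on $Y$. In the one-sided case, $\rho$ is comparable on $Y$ to the nondecreasing function $V(\mu^*+\nu)$. Thanks to $\eta$, that function lies between $n^{-m}/C$ and $C$ on $(1/n,3)$.

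Cut the remaining part of $Y$ at $0$ and $1$, and at $x$ or the endpoints of $I$. In the one-sided case, also cut where $V(\mu^*+\nu)$ passes a power of two. This gives at most $C\log n$ open intervals $J$, and each cut point contributes at most $\beta$.

On each $J$ we have $\rho\asymp\rho_J$ for a constant $\rho_J\le C$. By monotonicity and Lemma A.3(iii), the functions $V\mu^*,V\nu,K\mu^*,K\nu$ have $BV(J)$-norm at most $C\rho_J$. It suffices to prove

$$\Big|\int_Jw\,dW\Big|\le C(a\mathcal E\sqrt{\log n}+\beta). \tag{15}$$

Put $r=\beta^2/(a^2\rho_J)\ge1/(Cn)$. By (6),

$$|W(I')|\le Ca\sqrt{\rho_J\max(|I'|,r)}\qquad\text{for intervals }I'\subset J. \tag{16}$$

If $|J|\le r$, then (15) follows from $\|w\|_{BV(J)}\le C$. Otherwise, divide $J$ into cells of length between $r$ and $2r$.

Let $v=w-w_0$, and let $c$ be the value of $w_0$ on $J$. Then $|c|\sqrt{\rho_J|J|}\le C\mathcal E$, and so $|cW(J)|\le Ca\mathcal E$. It remains to bound $\int_Jv\,dW$.

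On $J$ write $\rho v=Kh_c=\tilde u+q$, where $q$ is $Qh_c$ minus its value at some point of $J$. Thus $\tilde u$ equals $Vh_c$ up to a constant. Apply Lemma A.3(i) to $\mu^*-\nu$ and Lemma A.3(iii) to $\mu^*+\nu$. In the one-sided case, use $\int_0^y|u|\le C\sqrt{\rho_J}\,\mathcal E$ for $y\in J$. We obtain

$$\|q\|_{BV(J)}+\|\tilde u\|_{L^2(J)}\le C\sqrt{\rho_J}\,\mathcal E,\qquad\operatorname{Var}_J\tilde u\le C\rho_J, \tag{17}$$

where $\operatorname{Var}_J$ denotes variation on $J$.

*Step 2: summability over blocks.* Let $\bar u$ be obtained by averaging $\tilde u$ over each cell. We claim that $J$ has a partition into consecutive unions of cells $B_l$, on each of which $\bar u$ has at most $C$ monotone pieces, and that there are constants $f_l$ with

$$\sum_l\|\tilde u-f_l\|_{L^2(B_l)}+\Big\|\sum_lf_l\mathbf 1_{B_l}\Big\|_{BV(J)}\le C\sqrt{\rho_J}\,\mathcal E. \tag{18}$$

If $J$ is disjoint from $(0,1)$, then $\tilde u$ is a polynomial of degree less than $m$, and we take $B_1=J$ and $f_1=0$.

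Now let $J\subset(0,1)$, and let the $B_l$ be the blocks. By (13) and Taylor's formula,

$$\frac{(-1)^m}{c_0}\int\varphi^{(d)}\tilde u=\int s!\,\theta^{-s}\varphi\,dh_c \tag{19}$$

for $\varphi$ with compact support in $J$ and bounded $d$th derivative. So $D^d\tilde u$ has one sign on each stretch of unmarked cells. Lemma A.1 gives the assertion on monotone pieces.

For type (T1), $D^d$ annihilates $\theta^st(\theta)$ on $J$. So for both types, (8) gives, almost everywhere on $J$,

$$\psi:=\frac{(-1)^m}{c_0}\Psi^{(d)}=v+p,\qquad p(z)=\frac1{c_0}\int\kappa(y-z)v(y)\,dy .$$

The points $y\in Y$ that contribute to this integral have $\rho(y)\ge\rho_J/C$. For $|y|\ge3$ we have $|\kappa(y-z)|+|\kappa'(y-z)|\le C\rho(y)$. Since $\|v\|\le\mathcal E$, it follows that $\|p\|_{BV(J)}\le C\mathcal E/\sqrt{\rho_J}$. Therefore $\tilde u=\rho\psi+f$ with $f=-\rho p-q$, and

$$\rho_J\|\psi\|_{L^2(J)}+\|f\|_{BV(J)}\le C\sqrt{\rho_J}\,\mathcal E. \tag{20}$$

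Put $e_l=\|\psi\|_{L^2(B_l)}$. Let $\rho_J\xi_l$ be the variation of $f$ on the closure of $B_l$ in $J$. On a complete block, Rolle's theorem gives

$$|\Psi^{(d-i)}|\le C|B_l|^{i-1/2}e_l,\qquad1\le i\le d.$$

Let $\chi$ be a cutoff for complete blocks $B_{l_1}$ and $B_{l_2}$. Then $|(\chi\Psi)^{(d-1)}|\le Ce_l$ on $B_l$ for $l_1\le l\le l_2$. Take $\varphi=\chi\Psi$ in (19); the right-hand side is nonpositive by (7). Substitute $\tilde u=\rho\psi+f$, and integrate the term containing $f$ by parts. This yields

$$\sum_{l_1<l<l_2}e_l^2\le C(e_{l_1}^2+e_{l_2}^2)+C\sum_{l_1\le l\le l_2}\xi_le_l .$$

By the inequality of arithmetic and geometric means, we may replace $\xi_le_l$ by $\xi_l^2$, with a larger $C$.

Fix $l$, and let $i_l$ be its distance to the index of the first or last complete block, whichever is nearer. Put $S_i=\sum_{|l'-l|\le i}e_{l'}^2$. For $1\le i\le i_l$ we get

$$S_{i-1}\le\vartheta S_i+\sum_{|l'-l|\le i}\xi_{l'}^2,\qquad\vartheta=\frac C{C+1}.$$

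By iteration,

$$e_l^2\le\vartheta^{i_l}\|\psi\|_{L^2(J)}^2+C\sum_{l'}\vartheta^{|l'-l|}\xi_{l'}^2 .$$

Take square roots, sum over $l$ and add the incomplete block. This gives $\sum e_l\le C\|\psi\|_{L^2(J)}+C\sum\xi_l$. In view of (20), inequality (18) holds with $f_l$ any value of $f$ on $B_l$.

*Step 3: conclusion.* Define $d\tilde W=dW/\rho$ on $J$. As $\|1/\rho\|_{BV(J)}\le C/\rho_J$, (16) gives

$$|\tilde W(I')|\le Ca\sqrt{\max(|I'|,r)/\rho_J}.$$

Now decompose

$$\int_Jv\,dW=\int_J\Big(q+\sum_lf_l\mathbf 1_{B_l}\Big)d\tilde W+\int_J(\tilde u-\bar u)\,d\tilde W+\sum_l\int_{B_l}(\bar u-f_l)\,d\tilde W .$$

The first term is at most $Ca\mathcal E$ in absolute value, by (17) and (18). Treating each cell separately bounds the second by $Ca\sqrt{r/\rho_J}\operatorname{Var}_J\tilde u\le C\beta$.

In the third term, $\varphi=(\bar u-f_l)\mathbf 1_{B_l}$ has level sets that consist of at most $C$ runs of cells. Apply (9) for Lebesgue measure, with $\tau_0=\|\varphi\|_{L^2}/\sqrt{|J|}$ and $\tau_1=\|\varphi\|_{L^2}/\sqrt r$. This bounds the $l$th summand by

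$$Ca\sqrt{(\log n)/\rho_J}\;\|\tilde u-f_l\|_{L^2(B_l)}.$$

Now (18) gives (15). □

**Proof of Lemma 6.4.** Let $H(g_{\tilde F},g)\le\delta$. Then $g_{\tilde F}-g$ has $L^1$-norm at most $C\delta$. The same bound holds in $L^2(\mathbb R)$ if $m\ge1$, and in $L^2[x/2,2x]$ if $m=0$, because the densities are bounded there.

Fix a smooth $\varphi$ with support in $(-1,1)$, having integral zero if $m=0$. Put $\phi(z)=\int_{(z-x)/h}^\infty\varphi$. Then

$$\Big|\int\varphi(y)(\tilde F-F)(x+hy)\,dy\Big|=\Big|\int\phi\,d(\tilde F-F)\Big|\le C\delta h^{1/2-m}.$$

Under Assumption A this follows by integrating $\prod_{i\le m}(1-D/b_i)\phi$ against $g_{\tilde F}-g$. Under Assumption B it follows from (13), applied to $\zeta\phi$, and Lemma A.3(i).

Let $\pi$ be a best approximating polynomial, and put $\Lambda(y)=(\tilde F-\pi)(x+hy)$ and $\gamma=e(x,h)+\delta h^{1/2-m}$. By integration by parts, every fixed smooth average of $\Lambda^{(i)}$ within $(-1,1)$ is $O(\gamma)$, for $j\le i\le s$. The function $\Lambda^{(s)}$ is monotone, so on $[-1/2,1/2]$ it lies between two such averages and is $O(\gamma)$. Downward induction gives the same bound for $\Lambda^{(s-1)},\dots,\Lambda^{(j)}$. Hence $|\tilde F^{(j)}(x)-\pi^{(j)}(x)|\le Ch^{-j}\gamma$. This applies in particular to $\tilde F=F$, and the lemma follows. □
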